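\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\PSH}{PSH}
\DeclareMathOperator{\vol}{vol}
\def\dc{dd^c}
\def\f{\varphi}
\def\e{\varepsilon}
\def\ac{{\rm ac}}
\def\cO{\mathcal O}
\def\cC{\mathcal C}
\def\B{\mathbb B}

\begin{document}
\title{K\"ahler currents without the bounded mass property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct K\"ahler currents on compact complex manifolds with no assumption on their Hermitian metrics. In dimension three we prove Boucksom's conjecture on currents of positive Monge--Amp\`ere mass, and Demailly's conjectural formula for the volume. In every dimension we prove the transcendental Morse inequality for closed forms with at least $n-1$ positive eigenvalues, and we reduce the general Morse conjecture to an inequality between smooth forms. The classes need not be nef. The main tool is a regularization of quasi-plurisubharmonic functions whose loss of positivity is a closed form, up to an exponentially small error.
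\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Estimates for degenerate Monge--Amp\`ere equations usually require a strictly positive current as a barrier, while the geometry only provides a positive volume. This happens in Dang's study of the Chern--Ricci flow \cite[Theorems A and 5.1]{Dang}. There the barrier is obtained from a non-collapsing condition together with the \emph{bounded mass property} of Guedj--Lu \cite{GL}. Xia--Zhang \cite{XZ} have shown that this property already fails on a Hopf threefold.

For closed forms, the passage from volume to strict positivity is expected to need no such assumption. This is the content of three well-known conjectures, which are the subject of this paper.

Let $X$ be a compact complex manifold of dimension $n$ and $\alpha$ a smooth closed real $(1,1)$-form. Write $\alpha_u=\alpha+\dc u$. We call $\alpha$ \emph{big} if its class contains a K\"ahler current. In that case $X$ is in Fujiki's class $\cC$, that is, bimeromorphic to a K\"ahler manifold \cite[Theorem 3.4]{DP}. Let $M_0(\alpha)$ be the integral of $\alpha^n$ over the set where $\alpha>0$. Let $M_1(\alpha)$ be its integral over the set where $\alpha$ has at most one negative eigenvalue. We put
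\[
\vol(\alpha)=\sup_{u\in\PSH(X,\alpha)}\int_X(\alpha_u)_\ac^n,
\qquad
c(\alpha)=\inf_{\phi\in C^\infty(X)}M_0(\alpha_\phi),
\]
where ``ac'' denotes the absolutely continuous part and $\sup\emptyset=0$. The condition $c(\alpha)>0$ is a version of uniform non-collapsing that makes sense for classes that are not nef.

\begin{conjecture}\label{conj}\
\begin{enumerate}
\item (Boucksom \cite{Bou}) If $\vol(\alpha)>0$, then $\alpha$ is big.
\item (Demailly \cite{Dem11}; see \cite[Conjecture 1.1]{KT}) The number $c(\alpha)$ equals $\vol(\alpha)$ if $\alpha$ is big, and vanishes otherwise.
\item (\cite[Conjecture 10.1(i)]{BDPP}) If $M_1(\alpha)>0$, then $\alpha$ is big and $\vol(\alpha)\ge M_1(\alpha)$.
\end{enumerate}
\end{conjecture}

Part (1) was treated by Boucksom \cite{Bou} on K\"ahler manifolds and on surfaces, and by Popovici \cite{Pop08} for integral classes. Later results in the non-K\"ahler setting assume a special Hermitian metric or the bounded mass property \cite{Chi,Wang,GL,BGL}. Part (2) is known in class $\cC$ \cite{Tos}, \cite[Corollary 0.5]{LMMQ}. For integral classes, part (3) is Demailly's holomorphic Morse inequality. Liu--Ma--Marinescu--Qin \cite{LMMQ} recently proved it on projective manifolds, on K\"ahler threefolds and, under a non-vanishing hypothesis, in class $\cC$. Here the point is to prove that $X$ belongs to class $\cC$.

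\subsection*{Threefolds}
Our first result settles parts (1) and (2) in dimension three.

\begin{bigthm}\label{thmA}
Let $\alpha$ be a smooth closed real $(1,1)$-form on a compact complex threefold. Then $\vol(\alpha)=c(\alpha)$, and $\alpha$ is big if and only if this number is positive.
\end{bigthm}

Thus a compact threefold is bimeromorphic to a K\"ahler manifold as soon as it carries a closed positive $(1,1)$-current with $\int T_\ac^3>0$, however singular $T$ may be.

\subsection*{Arbitrary dimension}
The next theorem proves part (3) for $(n-1)$-positive forms, for which $M_1(\alpha)=\int_X\alpha^n$.

\begin{bigthm}\label{thmB}
Let $\alpha$ be a smooth closed real $(1,1)$-form on a compact complex $n$-fold $X$, with at least $n-1$ positive eigenvalues at every point. If $\int_X\alpha^n>0$, then $\alpha$ is big and $\vol(\alpha)\ge\int_X\alpha^n$.
\end{bigthm}

We also obtain part (1) under a condition on the polar set of the extremal function $V_\alpha=\sup\{u\in\PSH(X,\alpha):u\le0\}$.

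\begin{bigthm}\label{thmC}
Assume that $\vol(\alpha)>0$ and that some $u_1\in\PSH(X,\alpha)$ has the following property:
\begin{equation}\label{eq:S}
\text{for every $L>0$ there is $t>0$ such that }u_1\le V_\alpha-L\text{ on }\{V_\alpha<-t\}.
\end{equation}
Then $\alpha$ is big and $\vol(\alpha)=c(\alpha)$.
\end{bigthm}

For instance, \eqref{eq:S} holds if $u_1\le(1+\delta)u$ for some negative $u\in\PSH(X,\alpha)$ and some $\delta>0$.

All three theorems come from one criterion. A \emph{blow-up} means a finite composition of blow-ups along smooth centres. We write $p:\mathbb P(\mathcal V)\to X$ for the bundle of hyperplanes in $\mathcal V$, and $\xi$ for a curvature form of $\cO(1)$ that is positive on the fibres.

\begin{bigthm}\label{thmD}
Suppose that every blow-up $X'$ of $X$ carries smooth closed real $(1,1)$-forms $\alpha,\sigma$ such that $c(\alpha)>0$ on $X'$ and $c(\xi+p^*\sigma)>0$ on $\mathbb P(T^*X'\oplus\cO)$. Then $X$ is in class $\cC$.
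\end{bigthm}

We do not prove Conjecture~\ref{conj} in full, and we do not treat the non-closed forms of \cite{Dang}. For parts (1) and (3), what remains is a lower bound for $c(\alpha)$; see Corollary~\ref{cor}.

Let us describe the proof of Theorem~\ref{thmD}. By induction on the dimension, proper subvarieties are in class $\cC$. This bounds the Monge--Amp\`ere mass of a potential wherever it is at most logarithmically singular along a fixed analytic set. A duality argument then gives a current that dominates $c\,\ell^{-n}\omega$ down to depth $\ell$ below such a logarithmic barrier. We remove the deeper singularities by regularization. Demailly's regularization \cite{Dem92} would lose too much positivity, because of the curvature of $TX$. We replace its round balls by convex bodies built from a singular metric on $T^*X$. The loss becomes a closed form plus $O(e^{-\ell})\,\omega$, and a K\"ahler current appears for large $\ell$.

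\subsection*{Organization of the paper}
Section~\ref{s:prelim} collects the tools. Section~\ref{s:est} contains the mass estimates, and Section~\ref{s:metric} constructs the singular metric. The regularization is carried out in Section~\ref{s:reg}. The theorems are proved in Section~\ref{s:proofs}.

\section{Preliminaries}\label{s:prelim}

Manifolds are compact and connected. A \emph{closed form} is a smooth closed real $(1,1)$-form, and $\dc=\frac i\pi\partial\bar\partial$. Throughout, $(Y,\omega)$ is a Hermitian manifold of dimension $n\ge2$. We fix finitely many coordinate balls $U_j\Subset U_j'$, with $Y=\bigcup U_j$ and $\omega\le\dc|z|^2\le2\omega$ on $U_j'$. Balls $B(x,r)$ are taken in these charts.

For a proper analytic set $Z$, put $s_Z=\log^+(1/{\rm dist}(\cdot,Z))$, with $s_\emptyset=0$. By \cite[Lemma 2.1]{DP} and the \L ojasiewicz inequality, there is a quasi-psh function $\psi_Z$, smooth outside $Z$, with $-C(s_Z+1)\le\psi_Z\le-s_Z$.

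\subsection{Recap on pluripotential theory}
Products of currents with unbounded potentials are non-pluripolar products \cite{BEGZ}. We use the Chern--Levine--Nirenberg (CLN) inequalities and three standard facts.

\begin{itemize}
\item[(F1)] A quasi-psh function $u$ is $\theta$-psh if and only if $(\theta_u)_\ac\ge0$. If $u\le v$ are quasi-psh, then $(\dc u)_\ac\le(\dc v)_\ac$ almost everywhere on $\{u=v\}$, as one sees by differentiating spherical means.
\item[(F2)] If $u$ is $\theta$-psh, then $\theta_u^n\ge(\theta_u)^n_\ac$.
\item[(F3)] Given $\theta$, there are $\nu\ge1$ and $C$ such that the mean of any $u\in\PSH(Y,\theta)$ over $B(x,r)$ is at least $\sup_Yu+\nu\log r-C$.
\end{itemize}

\begin{lemma}\label{l:skoda}
Let $u$ be quasi-psh and $a>0$. There are a proper analytic set $Z$ and $C>0$ such that $u\le-C^{-1}s_Z+C$, and the mean of $u$ over $B(x,r)$ is at least $a\log r-C(s_Z(x)+1)$.
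\end{lemma}
\begin{proof}
Take $m\ge n/a$, and let $Z$ be the zero set of the multiplier ideal of $e^{-2mu}$. By Skoda's theorem the Lelong numbers of $u$ on $Z$ are at least $1/m$, which gives the upper bound. If $g$ is a local generator of the ideal, Jensen's inequality gives
\[
\log|g(x)|^2-2m\,\underset{B(x,r)}{\rm mean}\,u\le\log\underset{B(x,r)}{\rm mean}\,|g|^2e^{-2mu}\le C-2n\log r .
\]
We conclude by the \L ojasiewicz inequality.
\end{proof}

We glue local functions by Richberg's method.

\begin{lemma}\label{l:glue}
Let $f_j$ be $\theta$-psh on $U_j$, with $f_i\le f_j+\delta$ on overlaps. Then there is a $(\theta+C\delta\omega)$-psh function $f$ with $f_j\le f\le f_j+3\delta$. The same holds over an open subset of $Y$, and for logarithms of seminorms on $T^*Y$.
\end{lemma}
\begin{proof}
Choose cut-off functions $\chi_j\in C_c^\infty(U_j)$ with values in $[0,1]$, such that the interiors of the sets $\{\chi_j=1\}$ cover $Y$. Take $f=\max_j(f_j+2\delta\chi_j)$.
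\end{proof}

For a seminorm $N$ on $T_x^*Y$, set $N^\circ=\{v\in T_xY:|\eta(v)|\le N(\eta)\text{ for all }\eta\}$. The next lemma is a duality argument familiar from the interpolation theory of Coifman--Semmes and S\l odkowski.

\begin{lemma}\label{l:max}
In a coordinate ball, let $f$ be psh and let $N_x(\eta)$ be a family of seminorms which is psh in $(x,\eta)$. Then
\[
F(x,\tau)=\max_{v\in N_x^\circ}f(x+e^\tau v)
\]
is psh on the open set where $x+e^\tau N_x^\circ$ lies in the ball. It is a convex increasing function of ${\rm Re}\,\tau$. The function $f$ may depend on further complex parameters.
\end{lemma}
\begin{proof}
The function $F$ is upper semicontinuous. Let $(x(\zeta),\tau(\zeta))$ be a small analytic disc and $v_0\in N^\circ_{x(0)}$. For $\eta(\zeta)$ holomorphic, $|\eta(0)(v_0)|$ is at most the mean of $N_{x(\zeta)}(\eta(\zeta))$ over the unit circle. By the Hahn--Banach theorem, $\eta\mapsto\eta(0)(v_0)$ is represented by a bounded function $v(\zeta)\in N^\circ_{x(\zeta)}$ on the circle. Its negative Fourier coefficients vanish, so it extends holomorphically to the disc, with $v(0)=v_0$. The submean inequality for $f(x(\zeta)+e^{\tau(\zeta)}v(\zeta))$ now gives the one for $F$.
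\end{proof}

\begin{lemma}\label{l:env}
If $\alpha$ is a pseudoeffective closed form and $V=V_\alpha$, then $\int_Y\alpha_V^n\le M_0(\alpha)$.
\end{lemma}
\begin{proof}
The usual argument is local. Balayage in small balls gives $\alpha_V^n=0$ on $\{V<0\}$. On $\{V=0\}$ we have $\alpha\ge0$. Moreover $\alpha_V^n\le\theta_V^n\le\theta^n$ there, for every Hermitian form $\theta\ge\alpha$, by the maximum principle \cite[Lemma 1.2]{GL}. Let $\theta$ tend to the positive part of $\alpha$.
\end{proof}

\subsection{Non-collapsing classes}
A \emph{Gauduchon form} is a positive definite $(n-1,n-1)$-form $\Omega$ with $\dc\Omega=0$. Part (1) below is Lamari's lemma \cite{Lam}. Part (2) follows \cite[Proposition 2.3]{Tos} and \cite[Section 5]{LMMQ}.

\begin{lemma}\label{l:dual}\
\begin{enumerate}
\item If a real $(1,1)$-current $S$ satisfies $\int S\wedge\Omega\ge0$ for all Gauduchon forms, then $S+\dc v\ge0$ for some distribution $v$.
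\item Let $\alpha$ be closed with $c(\alpha)>0$, and let $f\ge0$ be a bounded $(n,n)$-form with $\int f\le c(\alpha)$. Then $(\alpha_u)_\ac^n\ge f$ for some $u\in\PSH(Y,\alpha)$. In particular $\vol(\alpha)\ge c(\alpha)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathcal K$ be the set of positive $(1,1)$-currents $R$ with $R_\ac^n\ge f$, where $f=0$ in (1). It is convex, stable under adding positive currents, and weakly closed \cite[Proposition 2.1]{Bou}. The image of $\dc$ is closed, and a Gauduchon form controls masses, so $\mathcal K+{\rm Im}\,\dc$ is closed. By the Hahn--Banach theorem it contains $S$, provided that for every Gauduchon form $\Omega$ there is $R\in\mathcal K$ with $\int S\wedge\Omega\ge\int R\wedge\Omega$. This proves (1).

For (2), write $\Omega=\chi^{n-1}$ with $\chi$ Hermitian, and solve the linear equation $\alpha_\phi\wedge\Omega=a\chi^n$ with $a$ constant. The arithmetic--geometric mean inequality gives $a>0$ and $c(\alpha)\le a^n\int\chi^n$. By H\"older's inequality, $R=(f/\chi^n)^{1/n}\chi$ satisfies $\int R\wedge\Omega\le a\int\chi^n=\int\alpha\wedge\Omega$.
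\end{proof}

\begin{lemma}\label{l:descent}
Let $\alpha$ be a closed form.
\begin{enumerate}
\item If $\pi$ is a blow-up, then $c(\pi^*\alpha)=c(\alpha)$.
\item Let $E$ be a smooth connected divisor and $\beta$ a curvature form of $\cO(E)$. If $c(\alpha)>0$, then $c((\alpha-s\beta)|_E)>0$ for some $s\ge0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $E$ be a smooth divisor with canonical section $h$, and put $\tau=\log|h|$. We first show that the potential in the definition of $c(\alpha)$ may be prescribed near $E$. Let $\chi$ be a cut-off function equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. Given smooth functions $\phi_0$ and $\phi$, consider $\phi_0+\chi(\tau/L)(\phi-\phi_0)$. On $\{-2L\le\tau\le-L\}$ its complex Hessian is bounded by $C(\omega+L^{-2}d\tau\wedge d^c\tau)$, whose $n$-th power has integral $O(1/L)$ there. So $M_0$ changes by $o(1)$ as $L\to\infty$. Potentials that vanish near an exceptional divisor descend, which proves (1).

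Suppose that (2) fails. For large $t$ the form $\alpha-t\beta$ is not pseudoeffective, so $c(\alpha-t\beta)=0$ by Lemma~\ref{l:dual}. Given $\e>0$, divide $[0,t]$ into intervals, on each of which a single $\phi\in C^\infty(E)$ satisfies $M_0((\alpha-s\beta)|_E+\dc\phi)<\e$. Let $[s'-\delta,s']$ be one of them, and let $\theta=\alpha-s'\beta+\dc\tilde\phi$ with $\tilde\phi|_E=\phi$. The form
\[
\theta_r=\theta+\delta\beta+\tfrac\delta2\dc\log(|h|^2+r^2)=\theta+\delta\kappa\beta+\delta\eta_r,
\qquad \kappa=\frac{r^2}{|h|^2+r^2},
\]
is cohomologous to $\alpha-(s'-\delta)\beta$. Here $\eta_r\ge0$ has rank one, and after rescaling it tends to the Fubini--Study form in the direction normal to $E$. Where $\theta_r>0$, the form $\theta+\delta\kappa\beta$ is positive on $\ker\eta_r$. Hence
\[
\limsup_{r\to0}M_0(\theta_r)\le M_0(\theta)+n\delta\int_0^1M_0\big((\theta+\delta\kappa\beta)|_E\big)\,d\kappa\le M_0(\theta)+n\delta\e.
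\]
By the first paragraph, $c(\alpha-(s'-\delta)\beta)\le c(\alpha-s'\beta)+n\delta\e$. Summing over the intervals gives $c(\alpha)\le nt\e$ for every $\e$, a contradiction.
\end{proof}

\section{A priori estimates}\label{s:est}

In this section we assume that \emph{every proper irreducible analytic subset of $Y$ is in class $\cC$}. We fix a proper analytic set $Z$ and a constant $\Lambda\ge1$.

\subsection{Mass estimate}

\begin{proposition}\label{p:mass}
There is $C>0$ such that every negative $u\in\PSH(Y,\omega)$ satisfies
\[
\int_{\{u>-\Lambda(s_Z+1)\}}(\omega_u)_\ac^n\le C.
\]
\end{proposition}
\begin{proof}
For $Z=\emptyset$, apply (F1), (F2) and CLN to $\max(u,-\Lambda)$.

Next let $Z$ be a K\"ahler submanifold. We use the fact that it has a Hermitian-symplectic neighbourhood. Let $r$ be a smooth retraction of a neighbourhood onto $Z$. Let $\varrho$ be obtained by patching the squared norms of local defining functions of $Z$. For large $A$, the closed real $2$-form $\Xi=r^*\omega_Z+A\dc\varrho$ has positive $(1,1)$-part near $Z$. Write $\Xi=\Xi^{1,1}+\zeta+\bar\zeta$, with $\zeta$ of type $(2,0)$.

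After scaling $\Xi$, all the functions $v=\max(u,\Lambda\psi_Z-\Lambda,-j)$ are $\Xi^{1,1}$-psh near $Z$. They are locally bounded outside $Z$, uniformly in $u$ and $j$. Since the forms $\zeta^k\wedge\bar\zeta^k$ are positive, $(\Xi^{1,1}+\dc v)^n\le(\Xi+\dc v)^n$. For a cut-off function $\chi$ equal to $1$ near $Z$, and for $k\ge1$,
\[
\int\chi\,\Xi^{n-k}\wedge(\dc v)^k=\int v\,\dc(\chi\,\Xi^{n-k})\wedge(\dc v)^{k-1}.
\]
The last integrand vanishes near $Z$, so the integral is uniformly bounded by CLN. Away from $Z$, CLN applies directly. We conclude by (F1) and (F2), letting $j\to\infty$.

In general we use induction on $\dim Z$. Each component $W$ of $Z$ is in class $\cC$. By Hironaka's resolution and Chow lemma, there is a blow-up $\pi$ of $Y$, with centres over a proper analytic subset of $W$, such that the strict transform $\widetilde W$ is smooth and K\"ahler. Let $Z'$ be the union of these subsets, and fix a small $\delta>0$. The induction hypothesis handles the regions where $s_{Z'}\ge\delta s_Z$ or where $s_Z$ is bounded.

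Let $x$ be any other point and $W$ a component nearest to $x$. Since $\|d\pi^{-1}\|\le Ce^{Cs_{Z'}}$, we have
\[
s_{\widetilde W}(\pi^{-1}x)\ge(1-C\delta)s_Z(x)-C\ge\tfrac12s_Z(x)-C .
\]
So this region is covered by the previous case, applied to $\widetilde W$ and $u\circ\pi$.
\end{proof}

\subsection{Strict positivity above a logarithmic barrier}
The next proof uses Chiose's Cauchy--Schwarz argument \cite{Chi}; see also \cite{Pop16}.

\begin{proposition}\label{p:gain}
Let $\alpha_0,\alpha$ be closed forms, with $c(\alpha_0)>0$ and $\alpha-\alpha_0$ pseudoeffective. There is $C>0$ such that for every $\ell\ge1$, some $u\in\PSH(Y,\alpha)$ with $-C\le\sup u\le0$ satisfies
\[
(\alpha_u)_\ac\ge C^{-1}\ell^{-n}\omega\quad\text{a.e. on }\{u>-\Lambda(s_Z+\ell)\}.
\]
\end{proposition}
\begin{proof}
We may assume $\alpha=\alpha_0$, since we can afterwards add a fixed negative $(\alpha-\alpha_0)$-psh function. Let $\mathcal P$ be the compact convex set of $\alpha$-psh functions with $\int u\,\omega^n=-C_0$, where $C_0$ is so large that they are all negative. Put $D=4\Lambda(s_Z+\ell)$ and $w_u=\max(1+u/D,0)\in[0,1]$.

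Let $\Omega$ be a Gauduchon form and $\mu=\omega\wedge\Omega$. Choose $u\in\mathcal P$ minimizing $I=\int w_u^2\,\mu$, and assume $I>0$. Lemma~\ref{l:dual} gives $v\in\mathcal P$ such that $\gamma=(\alpha_v)_\ac$ satisfies $\gamma^n\ge c(\alpha)w_u^2\mu/I$. By minimality, $\int w_u(v-u)D^{-1}\mu\ge0$. Hence
\[
\int_{\{v>-D\}}w_u\,\mu\ge\int w_u(1+v/D)\,\mu\ge I .
\]
Proposition~\ref{p:mass}, applied to $v/(C\ell)$, gives $\int_{\{v>-D\}}\gamma^{n-1}\wedge\omega\le C\ell^n$. Diagonalizing $\gamma$ shows that $(\gamma\wedge\Omega)(\gamma^{n-1}\wedge\omega)\ge\frac1n\gamma^n\cdot\mu$ as densities. By the Cauchy--Schwarz inequality,
\[
C\ell^n\int\alpha\wedge\Omega\ge\frac{c(\alpha)}{nI}\Big(\int_{\{v>-D\}}w_u\,\mu\Big)^2\ge\frac{c(\alpha)}n\,I .
\]
Thus $\min_{u\in\mathcal P}\int(\tau w_u^2\omega-\alpha)\wedge\Omega\le0$ for every $\Omega$, where $\tau=C^{-1}\ell^{-n}$. This also holds when $I=0$.

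The last integral is convex and continuous in $u$, and linear in $\Omega$. By the minimax theorem a single $u\in\mathcal P$ works for all $\Omega$. By Lemma~\ref{l:dual}(1), there is $v\in\mathcal P$ with $\alpha_v\ge\tau w_u^2\omega$. The function $(u+v)/2$ has the required property, since $w_u\ge1/2$ wherever $(u+v)/2>-D/4$.
\end{proof}

\section{Singular metrics on vector bundles}\label{s:metric}

\begin{definition}
A torsion-free coherent sheaf on $Y$ is \emph{almost negative} if, outside an analytic set of codimension at least two, it carries a Hermitian seminorm with two properties. It is definite almost everywhere, and its logarithm is $\theta$-psh on the total space for some closed form $\theta$ on $Y$.
\end{definition}

On a vector bundle such a seminorm extends across the analytic set. Line bundles are almost negative, and so are subsheaves of almost negative sheaves. The property also passes to tensor products and exterior powers. Indeed, after a local twist, convolution approximates the seminorm from above by smooth Griffiths seminegative metrics. Finally it passes to duals, since $\mathcal G^*=\bigwedge^{{\rm rk}\,\mathcal G-1}\mathcal G\otimes(\det\mathcal G)^{-1}$ in codimension one.

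\begin{proposition}\label{p:metric}
Let $\mathcal V$ be a holomorphic vector bundle of rank at least two on $Y$. If $\vol(\xi+p^*\sigma)>0$ on $P=\mathbb P(\mathcal V)$ for some closed form $\sigma$ on $Y$, then $\mathcal V$ is almost negative.
\end{proposition}
\begin{proof}
Choose $w\in\PSH(P,\xi+p^*\sigma)$ whose current has positive absolutely continuous Monge--Amp\`ere mass. Let $\mathcal I_k$ be the multiplier ideal of $e^{-2kw}$, and put
\[
\mathcal F_k=p_*\big(K_{P/Y}\otimes\cO(k)\otimes\mathcal I_k\big),\qquad
\mathcal G_k=p_*\big(K_{P/Y}\otimes\cO(k-1)\otimes\mathcal I_k\big)\subset\mathcal F_{k-1}.
\]
Over a ball where $\sigma=\dc\rho$, the weight $w+\rho$ defines a semipositive singular metric on $\cO(1)$. By \cite{PT}, \cite[Theorem 21.1]{HPS}, the corresponding fibrewise $L^2$ metric on $\mathcal F_k$ is semipositively curved. A change of $\rho$ multiplies this metric by a scalar factor. So $\mathcal F_k^*$ is almost negative, with $\theta=k\sigma$. It follows that $\mathcal F_k$ and $\mathcal G_k$ are almost negative for $k\ge2$.

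We claim that $\mathcal G_k\ne0$ for some $k\ge2$. By Fubini's theorem and (F2), the restriction $w_y$ of $w$ to the fibre $P_y$ has positive non-pluripolar mass for $y$ in a set of positive measure. Choose such a $y$ outside the countably many analytic sets over which flatness of $\cO_P/\mathcal I_k$, or base change for $\mathcal G_k$, fails. By Darvas--Xia \cite[Theorem 1.1]{DX}, positivity of the mass implies that
\[
h^0\big(P_y,K_{P_y}\otimes\cO(k-1)\otimes\mathcal I(e^{-2kw_y})\big)
\]
grows like $k^{\dim P_y}$. By the Ohsawa--Takegoshi theorem, $\mathcal I(e^{-2kw_y})\subset\mathcal I_k\cdot\cO_{P_y}$. This proves the claim.

Multiplication by $p_*\cO(1)=\mathcal V$ now embeds $\mathcal V$ in $\mathcal{H}om(\mathcal G_k,\mathcal F_k)$, which is almost negative.
\end{proof}

\section{Regularization with a closed loss of positivity}\label{s:reg}

This section is devoted to the following result.

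\begin{theorem}\label{t:core}
Assume that
\begin{enumerate}
\item[(a)] $c(\alpha_0)>0$ for some closed form $\alpha_0$ on $Y$;
\item[(b)] $T^*Y\oplus\cO$ is almost negative;
\item[(c)] every proper irreducible analytic subset of every blow-up of $Y$ is in class $\cC$.
\end{enumerate}
Then $Y$ carries a K\"ahler current.
\end{theorem}

\subsection{Notation}
Let $\theta$ be the closed form given by (b). It is pseudoeffective, because of the summand $\cO$. Let $H_0$ be the seminorm on $T^*Y$, scaled so that $H_0\le|\cdot|_\omega$. The logarithm $\f_0$ of the product of its singular values is $\theta'$-psh for some closed form $\theta'$, and $H_0\ge e^{\f_0}|\cdot|_\omega$.

Put $\alpha=\alpha_0+\theta+\theta'$. Choose negative functions $w\in\PSH(Y,\alpha_0+\theta')$ and $w'\in\PSH(Y,\alpha_0+2\theta)$. Set $H=e^wH_0$ and $\f=\f_0+w+w'$. Then
\begin{equation}\label{eq:H}
e^{\f}|\eta|\le H(\eta)\le|\eta|,\qquad \log H\text{ is $\alpha$-psh},\qquad \f\in\PSH(Y,2\alpha).
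\end{equation}
Let $Z_0$ be given by Lemma~\ref{l:skoda} for $\f$ and $a=1/100$, and write $s_0=s_{Z_0}$. Let $\nu$ be the constant of (F3) for $\alpha$, and let $\rho$ denote a potential of $\alpha$ in a chart.

Below, $\e>0$ is small and $\ell=\log(1/\e)$. Constants $C$ do not depend on $\e$. Let $\B$ be the unit ball of $\omega$. A balanced convex body $B\subset T_xY$ is \emph{small} if $r\B\subset B\subset R\B$ with $R^2\le\e r$. This forces $R\le\e$.

Let $f$ be $(m\alpha+\delta\omega)$-psh, with $m$ and $\delta\ge0$ bounded independently of $\e$. In the chart $U_j$, put $\rho_f=m\rho+\delta|z|^2$ and
\begin{equation}\label{eq:F}
F_j(x,t)=\max_{v\in e^tB}(f+\rho_f)(x+v)-\rho_f(x).
\end{equation}
A change of chart moves $x+v$ by $O(|v|^2)$. Hence, whenever $e^tB$ is small,
\begin{equation}\label{eq:charts}
F_j(x,t)=\max_{x+e^tB}f+O(\e),\qquad F_i(x,t-C\e)\le F_j(x,t)+C\e .
\end{equation}

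\subsection{Two potentials with different singularities}
The bodies $H_x^\circ$ degenerate where $\f$ is very negative. To make them small without destroying their curvature bound, we need a difference of two potentials that lies below $\f$. We first obtain a weaker statement.

\begin{lemma}\label{l:weak}
There are negative $u_0,u_1\in\PSH(Y,\alpha)$ and $c_0>0$, independent of $\e$, such that whenever $\f(x)>-\infty$,
\[
\sup_{B(x,r)}u_0\ge u_1(x)+c_0|\f(x)|-C\ell,\qquad r=e^{2\f(x)-2\ell}.
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{l:skoda} there is $C_1>0$ with the following property. If $|\f(x)|\ge C_1s_0(x)$, then the mean of $\f$ over $B(x,r)$ is at least $\f(x)+\frac12|\f(x)|-C\ell$. Put $\Lambda=\nu(2C_1+1)+1$.

Let $\widetilde Y\to Y$ be a blow-up that principalizes the ideal of $Z_0$. Let $\psi$ be the logarithm of the norm of the canonical section of the resulting divisor $D$, normalized so that $-C(s_0+1)\le\psi\le-s_0$. Note that $\dc\psi$ is bounded outside $D$. Proposition~\ref{p:gain} on $\widetilde Y$ gives a negative $\alpha$-psh function $u$ such that $(\alpha_u)_\ac$ dominates a Hermitian form of $\widetilde Y$ on $\{u\ge2\Lambda\psi\}$. Set
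\[
u_1=\tfrac12u+\tfrac14\f,\qquad u_0=\max\big(u_1,\ u_1+\delta(u_1-\Lambda\psi)\big).
\]
The second entry is the larger one only where $u\ge2\Lambda\psi$. So by (F1), $u_0$ is $\alpha$-psh outside $D$ for small $\delta>0$. It is also bounded above for small $\delta$, since $u_1\le-C^{-1}s_0+C$. Hence it defines an $\alpha$-psh function on $Y$.

If $|\f(x)|\ge C_1s_0(x)$, the desired inequality follows from $u_0\ge u_1$, by taking means over $B(x,r)$. Otherwise, use the ball of radius $\min(r,\frac12e^{-s_0(x)})$. On it $-\psi\ge s_0(x)-C$, and (F3) gives $\sup u_1\ge-(\Lambda-1)s_0(x)-C\ell$. Therefore
\[
\sup u_0\ge u_1(x)+\delta s_0(x)-C\ell ,
\]
which suffices. Finally, subtract a constant from $u_0$.
\end{proof}

\begin{lemma}\label{l:sep}
There is $k>1$ such that for every small $\e$, some negative function $b\in\PSH(Y,k\alpha+C\e\omega)$ satisfies $(k-1)u_1\le b+\f+C\ell$.
\end{lemma}
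\begin{proof}
Define $F_j$ by \eqref{eq:F}, with $f=u_0$ and $B=H_x^\circ$. Put $q=(k-1)u_1-A\ell$ and
\[
b_j(x)=\inf_{t<\rho(x)-C_0}\max\big(kF_j(x,t),\ q(x)-t\big),
\]
where $C_0$ is so large that the bodies stay in the chart. Substitute $t=t'+\rho(x)$. By Lemma~\ref{l:max}, both $k(F_j+\rho)$ and $q+(k-1)\rho-t'$ are psh in $(x,t')$. By Kiselman's minimum principle \cite{Kis}, $b_j$ is $k\alpha$-psh.

Let $t_1=\f(x)-\ell$. By \eqref{eq:H}, the body $e^tH_x^\circ$ is small for $t\le t_1$. For $t=t_1$ it contains the ball of Lemma~\ref{l:weak}. That lemma and (F3) give
\[
F_j(x,t_1)\ge u_1(x)+c_0|\f(x)|-C\ell,\qquad F_j(x,t_1)\ge-C(|\f(x)|+\ell).
\]
Choosing first $k$ and then $A$ large, we obtain $kF_j(x,t_1)\ge q(x)-t_1$. Since $F_j$ increases with $t$, the infimum may be restricted to $t\le t_1$.

This has two consequences. First, $b_j\ge q-t_1\ge q-\f$. Second, $b_i\le b_j+C\e$ by \eqref{eq:charts}. Both inequalities hold where $\f>-\infty$, so that $q\le b_j+\f$ and $b_i\le b_j+C\e$ everywhere. Also $b_j\le C$. We apply Lemma~\ref{l:glue} and subtract a constant.
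\end{proof}

\subsection{Gauges}
We will choose large constants $L_0$, $L$, $\Lambda$ in this order, all before $\e$. Put $K=Lk$. Multiplying the function of Lemma~\ref{l:sep} by $L$, we obtain negative functions
\begin{equation}\label{eq:qb}
q=(K-1)u_1-C\ell,\qquad b\in\PSH(Y,K\alpha+C\e\omega),\qquad q\le b+L(\f-\ell).
\end{equation}
Let $Z$ be the union of $Z_0$ and the set given by Lemma~\ref{l:skoda} for $(K-1)u_1$ and $a=1/100$. It depends on neither $\e$ nor $\Lambda$. Write $s=s_Z$.

\begin{definition}
A \emph{gauge of type $(m,\delta)$} consists of a fibrewise norm $N$ on $T^*(Y\setminus Z)$ and a real function $g$ on $Y\setminus Z$, bounded above, such that $\log N$ and $g$ are $(m\alpha+\delta\omega)$-psh. We require that for each $x\notin Z$ the body $B_x=e^{-g(x)}N_x^\circ$ satisfies, for some $R=R(x)$,
\begin{equation}\label{eq:gauge}
R^{3/2}\B\subset B_x\subset R\B,\qquad L_0(s_0+\ell)\le\log(1/R)\le\Lambda(s+\ell).
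\end{equation}
\end{definition}

These bodies are small if $L_0\ge2$. Given a gauge, an $(m'\alpha+\delta'\omega)$-psh function $f$ on $Y$, and $\lambda>0$, we form the Kiselman--Legendre transform
\[
f_j(x)=\inf_{t<0}\big(F_j(x,t)-\lambda t\big),
\]
where $F_j$ is given by \eqref{eq:F} with $B=B_x$. Then
\begin{equation}\label{eq:loss}
f_j+\lambda g\ \text{ is }\ \big((m'+\lambda m)\alpha+2(\delta'+\lambda\delta)\omega\big)\text{-psh on }U_j\setminus Z.
\end{equation}
To see this, let $\hat g=g+m\rho+\delta|z|^2$, which is psh, and substitute $t=t'+\hat g(x)$. By Lemma~\ref{l:max}, $F_j+\rho_f-\lambda t'$ is psh on the domain $\{t'+\hat g<0\}$, which is pseudoconvex over small balls. Its infimum in $t'$ is $f_j+\rho_f+\lambda\hat g$, and the minimum principle applies.

In \eqref{eq:loss}, the non-closed loss $\delta$ is multiplied by the slope $\lambda$. We use this to shrink $\delta$ by iteration.

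\begin{proposition}\label{p:gauge}
For suitable $L_0,L,\Lambda$ and every small $\e$, there is a gauge of type $(m,\delta)$ with $0\le m\le2K$ and $\delta\le C\e$.
\end{proposition}
\begin{proof}
If $\Lambda$ is large, $N=e^{L_0(\psi_{Z_0}-\ell)}|\cdot|_\omega$ and $g=0$ define a gauge of type $(0,C)$. We show that a gauge of type $(m,\delta)$ yields one of type
\[
(K+m/4,\ \delta/2+C\e),
\]
with constants independent of the gauge. Finitely many iterations then prove the proposition. Throughout we take $\lambda=1/8$.

\emph{Step 1: transforms of $q$ and $b$.} By \eqref{eq:charts}, the transforms of $q$ in different charts differ by $O(\e)$, and so do those of $b$. Lemma~\ref{l:glue} glues them to functions $\tilde q$ and $\tilde b$. We have $\tilde b\le C$.

\emph{Step 2: transform of $H$.} Apply \eqref{eq:F} to $f=\log H(\cdot,\eta)$, where the covector $\eta$ is constant in the chart. Put $\f^\sharp(x)=\max_{x+B_x}\f$. By Lemma~\ref{l:skoda} and \eqref{eq:gauge}, for $|\eta|=1$ and $L_0$ large,
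\[
F_j(x,0)\ge\f^\sharp-C\ge\tfrac3{200}\log R-C(s_0+1)\ge\tfrac1{20}\log R .
\]
The function $F_j(x,\cdot)$ is convex, and it is at most $C$ for $t\le\log(1/R)-C$. So its slope on $\{t\le0\}$ is at most $1/8$. The transform therefore equals $F_j(x,0)$, and it is the logarithm of a norm $H_j\ge R^{1/20}|\cdot|_\omega$.

Two covectors that agree at $x$, and are constant in two different charts, differ by $O(R|\eta|)$ on $x+B_x$. This is $O(\e H_j(\eta))$. Together with \eqref{eq:charts} and the slope bound, it gives $|\log H_i-\log H_j|\le C\e$. Gluing yields a norm $\tilde H$ with
\[
e^{\f^\sharp-C}|\eta|\le\tilde H(\eta)\le e^C|\eta| .
\]

\emph{Step 3: the new gauge.} Put
\[
N'=e^{\tilde q+2\lambda g}\tilde H,\qquad g'=\tilde b+2\lambda g .
\]
By \eqref{eq:loss}, this pair has the announced type. Its bodies are $B'_x=e^{\tilde q-\tilde b}\tilde H_x^\circ$. With $\log R'=\tilde q-\tilde b+C$, we thus have $R'e^{\f^\sharp-C}\B\subset B_x'\subset R'\B$.

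By \eqref{eq:qb}, $q\le b+L(\f^\sharp(x)-\ell)$ on $x+B_x$. Hence
\begin{equation}\label{eq:R}
\log R'\le L(\f^\sharp-\ell)+C .
\end{equation}
If $L\ge2$ and $\e$ is small, this gives $e^{\f^\sharp-C}\ge R'^{1/2}$, which is the first condition in \eqref{eq:gauge}.

Since $R\le e^{-s_0}$, Lemma~\ref{l:skoda} gives $\f^\sharp\le-C^{-1}s_0+C$, with $C$ independent of $L$. So \eqref{eq:R} implies $\log(1/R')\ge L_0(s_0+\ell)$, once $L$ is large and $\e$ is small.

Finally, Lemma~\ref{l:skoda} for $q$ and the inequality $\lambda>1/100$ give
\[
\log R'\ge\tilde q-C\ge\tfrac3{200}\log R-C(s+\ell)\ge-\big(\tfrac3{200}\Lambda+C\big)(s+\ell).
\]
Here $C$ does not depend on $\Lambda$, so it suffices to take $\Lambda\ge2C$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:core}}
Fix the gauge of Proposition~\ref{p:gauge}, and put $\Lambda_1=3\nu\Lambda$. Let $\Lambda_2$ be a much larger constant, independent of $\e$. Proposition~\ref{p:gain} gives $u\in\PSH(Y,\alpha)$ with $-C\le\sup u\le0$ and
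\[
(\alpha_u)_\ac\ge2\tau\omega\ \text{ on }\{u>-\Lambda_2(s+\ell)\},\qquad\tau=C^{-1}\ell^{-n}.
\]
Fix $A$ such that $\psi_Z+A|z|^2$ is psh in each chart, and consider
\[
f=\max\big(u+\rho-\tau|z|^2,\ \Lambda_1(\psi_Z+A|z|^2-\ell)\big).
\]
The first entry is the larger one only where $u>-\Lambda_2(s+\ell)$. So $f$ is psh, by (F1).

Let $x\notin Z$ and $-1\le t\le0$. By (F3), the maximum of the first entry over $x+e^tB_x$ is at least $\frac32\nu\log R-C$. On the same set, the second entry is at most
\[
-\Lambda_1\big(\min(s(x),\log(1/R))+\ell\big)+C\le3\nu\log R+C .
\]
For small $\e$, the maximum of $f$ is therefore attained by the first entry. Consequently
\[
G_j(x,t):=\max_{x+e^tB_x}f-\rho(x)+\tau|z(x)|^2=\max_{x+e^tB_x}u+O(\e)\qquad(-1\le t\le0).
\]

As in Step 2 above, the slope of $G_j(x,\cdot)$ on $\{t\le0\}$ is at most $2\nu$. By \eqref{eq:charts}, the functions $G_j(\cdot,0)$ then differ by $O(\e)$ on overlaps. They also coincide with the Kiselman--Legendre transforms of slope $2\nu$. The proof of \eqref{eq:loss} shows that
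\[
(1+2\nu m)\alpha+\dc\big(G_j(\cdot,0)+2\nu g\big)\ge(\tau-C\e)\,\omega\quad\text{on }U_j\setminus Z .
\]
We glue these functions by Lemma~\ref{l:glue}. The result is bounded above, so it extends across $Z$. We obtain a closed current that dominates $(C^{-1}\ell^{-n}-Ce^{-\ell})\,\omega$ on $Y$. For large $\ell$ it is a K\"ahler current. \qed

\section{Proofs of the main theorems}\label{s:proofs}

\subsection{Proof of Theorem~\ref{thmD}}
Call $Y$ \emph{admissible} if there are a blow-up $X'$ of $X$ and connected submanifolds
\[
X'=Y_n\supset Y_{n-1}\supset\dots\supset Y_d=Y,\qquad\dim Y_j=j .
\]
A blow-up of an admissible manifold is admissible: blow up the same centres in $X'$ and take strict transforms. We prove by induction on $d$ that admissible manifolds are in class $\cC$. The case $d\le1$ is clear, and the case $d=n$ is the theorem.

Let $d\ge2$. We check the hypotheses of Theorem~\ref{t:core}. Applying Lemma~\ref{l:descent}(2) along the chain gives (a).

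Applying it along the chain $p^{-1}(Y_j)$ gives $c(\xi+p^*\sigma')>0$ on $p^{-1}(Y)$, for some closed form $\sigma'$ on $Y$. By Lemma~\ref{l:dual} and Proposition~\ref{p:metric}, the bundle $(T^*X'\oplus\cO)|_Y$ is almost negative. Hence so are its dual, the subbundle $TY\oplus\cO$, and the dual of the latter. This is (b).

By Hironaka's theorem, a proper irreducible analytic subset of a blow-up of $Y$ is the image of a smooth connected divisor in a further blow-up. This divisor is admissible of dimension $d-1$. Since class $\cC$ is stable under images \cite{Fuj,Var}, we get (c).

Thus $Y$ carries a K\"ahler current, and it is in class $\cC$ by \cite[Theorem 3.4]{DP}. \qed

\medskip
Once $X$ is known to be in class $\cC$, every $\alpha$ with $\vol(\alpha)>0$ is big. This follows from \cite[Theorem 4.7]{Bou} on a K\"ahler modification, and we use it below without comment.

\subsection{Proof of Theorem~\ref{thmB}}
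We may assume $n\ge2$. We first show that every closed $(n-1)$-positive form satisfies
\begin{equation}\label{eq:cB}
c(\alpha)\ge\int_X\alpha^n .
\end{equation}
Let $(E,\omega_E)$ be a flat elliptic curve. Stretch a Hermitian metric on $X$ in the direction where $\alpha$ is negative. This gives a metric $\omega$ for which $n-1$ eigenvalues of $\alpha$ stay above a fixed positive constant, while the negative part of the remaining one is as small as we wish. Then the eigenvalues of $\alpha+\omega_E$ with respect to $\omega+\omega_E$ lie in the G\aa rding cone $\Gamma_n\subset\mathbb R^{n+1}$.

Given $\phi\in C^\infty(X)$, let $u$ be the largest $(\alpha+\omega_E,n)$-subharmonic function on $X\times E$ below $\phi$. By Chu--McCleerey \cite{CM}, such envelopes on compact Hermitian manifolds are of class $C^{1,1}$. By translation invariance, $u$ is a function on $X$. The eigenvalues $\lambda$ of $\alpha_u$ satisfy $(\lambda,1)\in\overline\Gamma_n$ almost everywhere. In particular at most one of them is negative, and $\sigma_{n-1}(\lambda)\ge0$.

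Almost everywhere on $\{u<\phi\}$, maximality gives $\sigma_n(\lambda)+\sigma_{n-1}(\lambda)=0$, so $\alpha_u^n\le0$. Almost everywhere on $\{u=\phi\}$, we have $\alpha_u=\alpha_\phi$, and $\alpha_u^n>0$ only where this form is positive. Hence $\int\alpha^n=\int\alpha_u^n\le M_0(\alpha_\phi)$, which is \eqref{eq:cB}.

Now let $f:X'\to X$ be holomorphic, and let $\theta$ be a closed form on $X'$ that is positive on $\ker df$. For small $t>0$, the form $f^*\alpha+t\theta$ is positive on the preimage of any hyperplane on which $\alpha$ is uniformly positive. So it has at most one non-positive eigenvalue. If $f$ is a blow-up or a projective bundle, its top self-intersection is also positive for small $t$. By \eqref{eq:cB} on these manifolds, Theorem~\ref{thmD} applies. Finally, $\vol(\alpha)\ge c(\alpha)\ge\int\alpha^n$. \qed

\subsection{Proof of Theorem~\ref{thmC}}
We claim that \eqref{eq:S} implies $\vol(\alpha)\le c(\alpha)$. On K\"ahler manifolds this inequality follows from the monotonicity of non-pluripolar masses \cite{WN}. Since \eqref{eq:S} depends only on the class of $\alpha$, it suffices to show that $\vol(\alpha)\le M_0(\alpha)$.

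Write $V=V_\alpha$. Given a negative $u\in\PSH(X,\alpha)$ and $\delta,L>0$, put
\[
u'=(1-\delta)u+\delta u_1,\qquad W=\max(u',V-L).
\]
By \eqref{eq:S}, $W=V-L$ on some set $\{V<-t\}$. For $j>t$, the bounded quasi-psh functions $\max(W,-j-L)$ and $\max(V,-j)-L$ agree on this open set. Their signed Monge--Amp\`ere measures both have total mass $\int\alpha^n$. By locality in the plurifine topology and Lemma~\ref{l:env},
\[
\int_{\{V>-j\}}\alpha_W^n=\int_{\{V>-j\}}\alpha_V^n\le M_0(\alpha).
\]
On $\{u'>V-L\}$ we have $\alpha_W^n\ge(1-\delta)^n(\alpha_u)^n_\ac$. Letting $j\to\infty$, $L\to\infty$ and $\delta\to0$ proves the claim. By Lemma~\ref{l:dual}, $\vol(\alpha)=c(\alpha)$.

The hypotheses of the theorem pass to blow-ups and to products, since extremal functions pull back and add. Let $X'$ be a blow-up of $X$, and keep the name $\alpha$ for the pulled-back form. By the claim, $c(\alpha)>0$ on $X'$. Likewise the sum of $\alpha$, $\alpha$ and the Fubini--Study form has $c>0$ on $X'\times X'\times\mathbb P^1$.

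Blow up $\Delta\times\{0\}$, where $\Delta$ is the diagonal. The exceptional divisor is $\mathbb P(T^*X'\oplus\cO)$, and Lemma~\ref{l:descent} gives $c(2p^*\alpha+s\xi)>0$ on it for some $s\ge0$. We must have $s>0$, since $M_0(p^*\alpha)=0$. So Theorem~\ref{thmD} applies. \qed

\subsection{Proof of Theorem~\ref{thmA}}
Big classes have positive volume, and $\vol\ge c\ge0$. So we may assume $\vol(\alpha)>0$, and by Theorem~\ref{thmC} it suffices to prove \eqref{eq:S}. Write $V=V_\alpha$ and $V_t=\max(V,-t)$.

\emph{Step 1: growth of masses.} For differences $v,w$ of bounded quasi-psh functions, put
\[
Q(v,w)=\int_X\dc v\wedge\dc w\wedge\omega=\int_Xv\,\dc w\wedge\dc\omega .
\]
This form is symmetric. Fix $A>0$. If $w$ is a difference of $A\omega$-psh functions, then $|Q(v,w)|\le C\|v\|_\infty$. If $v$ is $A\omega$-psh, then
\begin{equation}\label{eq:Q}
\int_X(A\omega+\dc v)^3=3A\,Q(v,v)+O(1).
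\end{equation}
For $t'\ge t$, locality and dominated convergence give
\[
\frac1tQ(V_t,V_{t'})=\int_X\max\Big(1+\frac Vt,0\Big)\dc V\wedge\dc\omega\ \xrightarrow[t\to\infty]{}\ \int_{\{V>-\infty\}}\dc V\wedge\dc\omega .
\]
The limit vanishes, because the non-pluripolar part of $\alpha_V$ is closed \cite[Theorem 1.8]{BEGZ}. Hence $Q(V_t,V_{t'})=o(t)$.

\emph{Step 2: no mass escapes to the polar set.} Fix $L>0$, and let $W\in\PSH(X,\alpha)$ satisfy $V-L\le W\le V$. For $t>L$ put
\[
\zeta_t=1+(V_{2t}-V_t)/t,\qquad V'=V_{3t},\qquad W'=\max(W,-3t).
\]
Then $\zeta_t$ equals $1$ on $\{V\ge-t\}$ and $0$ on $\{V\le-2t\}$, and $|W'-V'|\le L$. By Stokes' theorem,
\[
\int_X\zeta_t(\alpha_W^3-\alpha_V^3)=\int_X(W'-V')\,\dc\zeta_t\wedge\big(\alpha_{W'}^2+\alpha_{W'}\wedge\alpha_{V'}+\alpha_{V'}^2\big).
\]
For a large fixed $A$, the right side is bounded in absolute value by
\[
\frac{CL}t\int_X\big(A\omega+\dc(V_t+V_{2t}+V'+W')\big)^3 .
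\]
By \eqref{eq:Q}, replacing $W'$ by $V'$ changes the last integral by $O(L+1)$. So by Step 1 this bound tends to $0$, uniformly in $W$. Together with Lemma~\ref{l:env}, this gives
\begin{equation}\label{eq:tight}
\int_X\alpha_W^3=\int_X\alpha_V^3\le M_0(\alpha),\qquad
\lim_{t\to\infty}\ \sup_W\int_{\{V<-t\}}\alpha_W^3=0 .
\end{equation}
Take $W=\max(u,V-L)$ with $u\le0$ an $\alpha$-psh function, and let $L\to\infty$. We get $\vol(\alpha)\le M_0(\alpha)$. This applies to every smooth representative of the class, so $c(\alpha)>0$.

\emph{Step 3: construction of $u_1$.} We may assume that $V$ is unbounded. Let $\mathcal P$ be the compact convex set of normalized negative $\alpha$-psh functions used in Proposition~\ref{p:gain}. Given $L$, choose $t$ so that the supremum in \eqref{eq:tight} is less than $c(\alpha)/2$.

Let $\mu$ be a probability measure with bounded density, carried by $\{V<-t\}$. Lemma~\ref{l:dual} gives $u\in\mathcal P$ with $(\alpha_u)^3_\ac\ge c(\alpha)\mu$. Applying \eqref{eq:tight} to $W=\max(u,V-L)$, we find $\mu(\{u>V-L\})\le1/2$. Since $u\le V$, it follows that $\int(u-V)\,d\mu\le-L/2$.

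By the minimax theorem, a single $v_L\in\mathcal P$ satisfies this inequality for all such $\mu$. Thus $v_L\le V-L/2$ almost everywhere on the open set $\{V<-t\}$, and hence everywhere on it. The function $u_1=\sum_{j\ge1}2^{-j}v_{4^j}$ satisfies \eqref{eq:S}. \qed

\subsection{The remaining inequality}

\begin{corollary}\label{cor}
If $M_1(\alpha)\le M_0(\alpha')$ for all cohomologous closed forms on all compact complex manifolds, then Conjecture~\ref{conj}(3) holds. If $\vol(\alpha)\le M_0(\alpha)$ for all closed forms on all compact complex manifolds, then Conjecture~\ref{conj}(1) and (2) hold.
\end{corollary}
\begin{proof}
The number $M_1$ is unchanged by blow-ups. On a projective bundle, $t^{-n}M_1(\xi+tp^*\alpha)$ tends to a positive multiple of $M_1(\alpha)$ as $t\to\infty$. So the first assertion follows from Theorem~\ref{thmD} and Lemma~\ref{l:dual}. For the second, note that the proof of Theorem~\ref{thmC} used \eqref{eq:S} only to obtain $\vol\le c$.
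\end{proof}

The first inequality is the one studied in \cite{LMMQ} on K\"ahler manifolds. We do not know whether either inequality holds in general.

\begin{thebibliography}{99}
\bibitem{Bou} S. Boucksom, \emph{On the volume of a line bundle}, Internat. J. Math. 13 (2002).
\bibitem{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun, T. Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013).
\bibitem{BEGZ} S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, \emph{Monge--Amp\`ere equations in big cohomology classes}, Acta Math. 205 (2010).
\bibitem{BGL} S. Boucksom, V. Guedj, C. H. Lu, \emph{Volumes of Bott--Chern classes}, arXiv:2406.01090.
\bibitem{Chi} I. Chiose, \emph{The K\"ahler rank of compact complex manifolds}, J. Geom. Anal. 26 (2016).
\bibitem{CM} J. Chu, N. McCleerey, \emph{Fully non-linear degenerate elliptic equations in complex geometry}, J. Funct. Anal. 281 (2021).
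\bibitem{Dang} Q.-T. Dang, \emph{Singularities of the Chern--Ricci flow}, arXiv preprint (2023).
\bibitem{DX} T. Darvas, M. Xia, \emph{The volume of pseudoeffective line bundles and partial equilibrium}, Geom. Topol. 28 (2024).
\bibitem{Dem92} J.-P. Demailly, \emph{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. 1 (1992).
\bibitem{Dem11} J.-P. Demailly, \emph{A converse to the Andreotti--Grauert theorem}, Ann. Fac. Sci. Toulouse Math. 20 (2011).
\bibitem{DP} J.-P. Demailly, M. P\u aun, \emph{Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold}, Ann. of Math. 159 (2004).
\bibitem{Fuj} A. Fujiki, \emph{Closedness of the Douady spaces of compact K\"ahler spaces}, Publ. RIMS 14 (1978).
\bibitem{GL} V. Guedj, C. H. Lu, \emph{Quasi-plurisubharmonic envelopes 2: Bounds on Monge--Amp\`ere volumes}, Algebr. Geom. 9 (2022).
\bibitem{HPS} C. Hacon, M. Popa, C. Schnell, \emph{Algebraic fiber spaces over abelian varieties: around a recent theorem by Cao and P\u aun}, Contemp. Math. 712 (2018).
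\bibitem{Kis} C. O. Kiselman, \emph{The partial Legendre transformation for plurisubharmonic functions}, Invent. Math. 49 (1978).
\bibitem{KT} S. Ko\l odziej, V. Tosatti, \emph{Morse-type integrals on non-K\"ahler manifolds}, Pure Appl. Math. Q. 17 (2021).
\bibitem{Lam} A. Lamari, \emph{Courants k\"ahl\'eriens et surfaces compactes}, Ann. Inst. Fourier 49 (1999).
\bibitem{LMMQ} B. Liu, X. Ma, G. Marinescu, X. Qin, \emph{Strong transcendental holomorphic Morse inequality on compact K\"ahler manifolds}, arXiv:2612.11167.
\bibitem{PT} M. P\u aun, S. Takayama, \emph{Positivity of twisted relative pluricanonical bundles and their direct images}, J. Algebraic Geom. 27 (2018).
\bibitem{Pop08} D. Popovici, \emph{Regularization of currents with mass control and singular Morse inequalities}, J. Differential Geom. 80 (2008).
\bibitem{Pop16} D. Popovici, \emph{Sufficient bigness criterion for differences of two nef classes}, Math. Ann. 364 (2016).
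\bibitem{Tos} V. Tosatti, \emph{Transcendental Morse inequality on K\"ahler manifolds}, arXiv:2608.30153.
\bibitem{Var} J. Varouchas, \emph{K\"ahler spaces and proper open morphisms}, Math. Ann. 283 (1989).
\bibitem{Wang} Z. Wang, \emph{On the volume of a pseudo-effective class and semi-positive properties of the Harder--Narasimhan filtration on a compact Hermitian manifold}, arXiv:1711.06388.
\bibitem{WN} D. Witt Nystr\"om, \emph{Monotonicity of non-pluripolar Monge--Amp\`ere masses}, Indiana Univ. Math. J. 68 (2019).
\bibitem{XZ} M. Xia, K. Zhang, \emph{A counterexample to the bounded mass property}, arXiv:2608.21053.
\end{thebibliography}
\end{document}
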